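\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{extthm}{Theorem}
\renewcommand{\theextthm}{\Alph{extthm}}

\begin{document}

\title{On the stability and the motion of the global monopole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The global monopole is the equivariant static solution of degree one of the
Ginzburg-Landau wave equation for maps from $\R^{1+3}$ to $\R^3$. Its energy is
infinite, and Goldhaber suggested in 1989 that it collapses. We prove that it is
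orbitally stable under all perturbations of finite energy, with no symmetry or
smallness assumption. We then express its position at all times in terms of the
initial data, up to a bounded error. Localized perturbations displace the
monopole by a bounded amount, whereas general ones can send it to infinity at
any rate $t^\alpha$ with $\alpha < 1/2$. Under small deformations of Goldhaber's
type, which do not decay at infinity, the core travels to first order at an
explicit constant velocity.
\end{abstract}

\section{Introduction}

This paper deals with the Ginzburg-Landau wave equation
\begin{equation}
\label{eq:wave}
\partial_t^2 u - \Delta u = (1 - |u|^2) u, \qquad u : \R \times \R^3 \to \R^3,
\end{equation}
known in field theory as the $O(3)$ Goldstone model. It has a static solution of
the form
$$
U(x) = f(r) \, \omega, \qquad r = |x|, \quad \omega = \frac{x}{|x|},
$$
whose profile $f$ increases from $0$ to $1$ (see~\cite{AF, Gu}). This solution
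is called the global monopole~\cite{BV}. Its translates $U_a := U(\cdot - a)$
are static solutions as well.

The static energy density attached to~\eqref{eq:wave} is
$$
e(u) := \frac{1}{2} |\nabla u|^2 + \frac{1}{4} (1 - |u|^2)^2.
$$
The energy of $U$ in a ball of radius $R$ grows like $4 \pi R$, and this
divergence lies behind a long debate on its stability. Goldhaber~\cite{Go}
observed that $\omega$ may be replaced by $g(\omega)$, for any conformal
diffeomorphism $g$ of the sphere, at no cost in energy. The gradient can be
concentrated along a half-line in this way, and he concluded that the monopole
collapses. Rhie and Bennett~\cite{RB} and Perivolaropoulos~\cite{Pe} argued that
the deformation merely pulls the core. Ach\'ucarro and Urrestilla~\cite{AU}
proved linear stability under decaying axisymmetric perturbations (see
also~\cite{Gu} for the linearized problem). As far as we know, the question has
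remained open for the nonlinear equation, even for small perturbations with
compact support.

We have two aims. The first one is to prove nonlinear orbital stability. The
second one is to find out where the monopole goes. We now state the results, and
we leave to Section~\ref{sec:strategy} the discussion of the methods and of the
earlier works on which they rely.

Let $H$ be the Hilbert space of maps $v \in L^6(\R^3, \R^3)$ with $\nabla v \in
L^2$, with norm $\| \nabla v \|_{L^2}$. Our energy space and its distance are
$$
E := \big\{ u \in U + H \, : \, 1 - |u|^2 \in L^2(\R^3) \big\}, \quad
d(u, w)^2 := \| \nabla (u - w) \|_{L^2}^2 + \big\| |u|^2 - |w|^2 \big\|_{L^2}^2.
$$
The set $E$ contains $U + H^1$ and is invariant by translations. It contains no
map $O U$ with $O \in O(3) \setminus \{ I \}$, so that the orbit of the monopole
in $E$ consists of its translates. We set
$$
D(u) := \min_{a \in \R^3} d(u, U_a),
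$$
and we call \textit{centre} of $u$ any point at which this minimum is attained.

\begin{prop}
\label{prop:renorm}
For any $u \in E$, the limit
$$
\cE(u) := \lim_{R \to + \infty} \int_{B_R} \big( e(u) - e(U) \big)
$$
exists and is finite, and $\cE(u(\cdot + a)) = \cE(u)$ for any $a \in \R^3$.
\end{prop}

This renormalized energy measures the distance to the orbit on the whole of $E$.

\begin{thm}
\label{thm:coer}
There exists $\kappa \in (0, 1/2]$ such that, for any $u \in E$,
$$
\kappa \, D(u)^2 \leq \cE(u) \leq \frac{1}{2} \, D(u)^2.
$$
\end{thm}

Equation~\eqref{eq:wave} has a unique global solution for any data $(u,
\partial_t u)(0) = (u_0, u_1)$ in $H^1_{\rm loc} \times L^2_{\rm loc}$ (see
Appendix~\ref{sec:cauchy}). The flow preserves our framework.

\begin{prop}
\label{prop:cauchy}
If $(u_0, u_1) \in E \times L^2$, then $u - u_0 \in \cC^0(\R, H^1) \cap
\cC^1(\R, L^2)$. In particular $u(t) \in E$ for all $t$. The quantity
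$\cE(u(t)) + \frac{1}{2} \| \partial_t u(t) \|_{L^2}^2$ is constant.
\end{prop}

Orbital stability follows, for perturbations of any size.

\begin{thm}
\label{thm:stab}
For any $(u_0, u_1) \in E \times L^2$ and any $t \in \R$,
$$
D(u(t))^2 + \| \partial_t u(t) \|_{L^2}^2 \leq \frac{1}{2 \kappa} \Big( D(u_0)^2
+ \| u_1 \|_{L^2}^2 \Big).
$$
\end{thm}

By the trace inequality~\eqref{eq:trace} below, the mean square distance between
$u(t)$ and the nearest monopole is then $O(1/r)$ on every sphere of radius $r$,
uniformly in time. No finite amount of energy makes the monopole collapse.

We turn to the motion of the centre. Denote by
$$
M_\rho v(y) := \frac{1}{4 \pi} \int_{\Sp} v(y + \rho \omega) \, d\omega
$$
the spherical means of a map $v$, and by $\Pi := I - \omega \otimes \omega$ the
tangential projection. To the data $(u_0, u_1) = (U + v_0, u_1) \in E \times
L^2$, we associate the number $\delta \geq 0$ and the functions $\Phi$ and $A$
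defined by
\begin{gather}
\delta^2 := d(u_0, U)^2 + \| u_1 \|_{L^2}^2, \nonumber \\
\label{eq:Phi}
\Phi(t, y) := - \frac{3}{2} \, t \, M_t v_0(y) - \frac{3}{8 \pi} \int_{B_t(y)}
\frac{\Pi u_1}{|x|} \, dx, \qquad A(t) := \Phi(t, 0).
\end{gather}
Our main result is the following law of motion.

\begin{thm}
\label{thm:motion}
There exists a universal constant $C$ with the following property. Let $(u_0,
u_1) \in E \times L^2$, let $t \geq 0$, and let $a(t)$ be a centre of $u(t)$.
Then
\begin{equation}
\label{eq:law}
|a(t)| \leq C \delta \big( 1 + \delta + \sqrt{t} \big) \qquad \text{and} \qquad
\big| a(t) - \Phi(t, a(t)) \big| \leq C \delta (1 + \delta).
\end{equation}
Moreover,
\begin{equation}
\label{eq:explicit}
|a(t) - A(t)| \leq C \delta \big( 1 + \delta + |A(t)|^\frac{1}{2} \big).
\end{equation}
\end{thm}

The error in the second inequality of~\eqref{eq:law} does not grow with time.
The law is not of Newton's type. For instance, a localized kick of momentum $P$
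gives no lasting velocity to the monopole. It displaces it by $3 P/(8 \pi)$, up
to the error in~\eqref{eq:law}. Stability without translations depends on the
decay of the data.

\begin{cor}
\label{cor:drift}
$(i)$ For any data in $E \times L^2$, we have $a(t) = o(\sqrt{t})$ as $t \to +
\infty$.

\noindent $(ii)$ Let $\Gamma : [0, + \infty) \to \R^3$ be any path with
$\Gamma(0) = 0$ and $\Gamma' \in L^2$. There exist data $(U, u_1)$, with
$\delta^2 = \frac{8 \pi}{3} \| \Gamma' \|_{L^2}^2$, such that
$$
|a(t) - \Gamma(t)| \leq C \delta \big( 1 + \delta + |\Gamma(t)|^\frac{1}{2}
\big)
$$
for any $t \geq 0$. In particular, the exponent $1/2$ in $(i)$ is optimal, and
$U$ is not Lyapunov stable in $E \times L^2$.

\noindent $(iii)$ Assume that $\eps := \delta + \| \, |x| v_0 \|_{L^\infty} + \|
u_1/|x| \, \|_{L^1} \leq 1$. Then $d(u(t), U) \leq C \eps$ for any $t \in \R$.
\end{cor}

Goldhaber's deformations modify $U$ at infinity, so they do not belong to $E$.
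They are still within reach, because the previous estimates hold at all
energies.

\begin{thm}
\label{thm:gold}
There exists a universal constant $C$ with the following property. Let $g \in
\cC^1(\Sp, \Sp)$ satisfy $\eps := \| g - {\rm id} \|_{\cC^1} \leq 1/2$, and set
$$
c := - \frac{3}{8 \pi} \int_{\Sp} g(\omega) \, d\omega.
$$
The solution to~\eqref{eq:wave} with data $u_0 = f(r) g(\omega)$ and $u_1 = 0$
satisfies
$$
\int_{B_R} \Big( |\partial_t u(t)|^2 + \big| \nabla (u(t) - U_{c t}) \big|^2 +
\big( |u(t)|^2 - |U_{c t}|^2 \big)^2 \Big) \leq C \eps^2 R,
$$
for any $t \geq 0$ and any $R \geq 1 + t$.
\end{thm}

The map in~\cite{Go} changes the polar angle $\theta$ into $\bar\theta$, where
$\tan(\bar\theta/2) = e^\xi \tan(\theta/2)$. For small $\xi$, it is equal to
$\omega - \xi \, \Pi e_3 + O(\xi^2)$, so that $c = \xi e_3 + O(\xi^2)$. When $R
= 1 + t$ and $|\xi| t$ is large, the integral of $|\nabla (U_{c t} - U)|^2$ on
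$B_R$ is of order $|\xi| t$, while the error in Theorem~\ref{thm:gold} is of
order $\xi^2 t$. The theorem therefore does detect the motion. For all times,
the core travels towards the pole at which the gradient was concentrated, as
predicted in~\cite{RB, Pe}.

We do not treat large deformations at infinity, such as the ones used
in~\cite{AU} to connect the monopole to the vacuum. Neither do we address
asymptotic stability, or the convergence of $a(t)$ for localized data.

\medskip

Throughout the paper, $B_R(y)$ is the open ball with centre $y$ and radius $R$,
and $B_R := B_R(0)$. The scalar product of the target $\R^3$ is $\langle \cdot,
\cdot \rangle$, and $\langle v, \nabla u \rangle$ is the vector with components
$\langle v, \partial_i u \rangle$. We set $h(x) := x/|x|$ and $q := 1 - f^2$,
and we denote their translates by $h_a$ and $q_a$. The notation $X \lesssim Y$
means that $X \leq C Y$ for a universal constant $C$. Integrals without a domain
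are taken on $\R^3$.

\section{Strategy of the proofs}
\label{sec:strategy}

We describe here the main steps, together with the earlier results that they
use. Short arguments are given in full, and the longer ones occupy
Sections~\ref{sec:quad} to~\ref{sec:gold}. Elementary facts about $U$, $H$ and
$E$ are gathered in the appendices.

\subsection{Concerning the renormalized energy and Proposition~\ref{prop:renorm}}

For $u = U + v \in E$, set
$$
\eta_v := |u|^2 - |U|^2 = 2 \langle U, v \rangle + |v|^2.
$$
Since $\Delta U = - q U$, we have the pointwise identity
\begin{equation}
\label{eq:pointwise}
e(u) - e(U) = \dv \langle v, \nabla U \rangle + \frac{1}{2} |\nabla v|^2 -
\frac{1}{2} q |v|^2 + \frac{1}{4} \eta_v^2.
\end{equation}
The last three terms are integrable, by the bound $q \lesssim r^{-2}$ and the
Hardy inequality. Fix $a \in \R^3$. By Lemma~\ref{lem:profile}, the normal
derivative of $U$ on $\partial B_R(a)$ is $O(R^{-2})$ as $R \to + \infty$. The
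flux of $\langle v, \nabla U \rangle$ through this sphere is therefore
$O(R^{-1/2})$ by~\eqref{eq:trace}. Hence the integral of $e(u) - e(U)$ on
$B_R(a)$ has a limit which does not depend on $a$, namely
\begin{equation}
\label{eq:expansion}
\cE(U + v) = \frac{1}{2} Q(v) + \frac{1}{4} \int \eta_v^2, \qquad Q(v) := \int
\big( |\nabla v|^2 - q |v|^2 \big).
\end{equation}
The sets $B_R(a) \setminus B_R$ and $B_R \setminus B_R(a)$ have the same volume,
which is $O(R^2)$, and $e(U) = R^{-2} + O(R^{-3})$ on both. Thus $\int_{B_R(a)}
e(U) - \int_{B_R} e(U) \to 0$, and $\cE(u(\cdot + a)) = \cE(u)$. This proves
Proposition~\ref{prop:renorm}. Since $q \geq 0$, it also proves the upper bound
in Theorem~\ref{thm:coer}.

\subsection{Concerning global coercivity and Theorem~\ref{thm:coer}}

A map is called locally minimizing for an energy if it minimizes this energy on
every bounded open set, for its own boundary values. We need two classification
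results. The first one is due to Millot and Pisante. The second one is due to
Almgren and Lieb, and builds on the work of Brezis, Coron and Lieb~\cite{BCL}.

\begin{extthm}[\cite{MP}]
\label{thm:MP}
Let $u \in H^1_{\rm loc}(\R^3, \R^3)$ be non-constant and locally minimizing for
$\int e(u)$, with $\int_{B_R} e(u) = O(R)$ as $R \to + \infty$. Then $u = O U_b$
for some $O \in O(3)$ and $b \in \R^3$.
\end{extthm}

\begin{extthm}[{\cite[Theorem 2.2]{AL}}]
\label{thm:AL}
Let $u \in H^1_{\rm loc}(\R^3, \Sp)$ be non-constant and locally minimizing for
$\int |\nabla u|^2$ among $\Sp$-valued maps. Then $u = O h_b$ for some $O \in
O(3)$ and $b \in \R^3$.
\end{extthm}

These statements are not quantitative. In a ball, Ignat and Nguyen proved that
the equivariant solution is a non-degenerate local minimizer~\cite{IN1}, with
constants depending on the size of the ball, and recently that it is the unique
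global minimizer~\cite{IN2}. Bousquet and Lamy~\cite{BL} obtained a quadratic
stability estimate for $h$ among $\Sp$-valued maps with one singularity. For the
planar vortex, Gravejat, Pacherie and Smets~\cite{GPS} proved a coercivity
estimate near the orbit. We use their device of leaving the square $\eta_v^2$
unexpanded, and of including $\| \eta_v \|_{L^2}$ in the distance. The
combination of a linear analysis with a compactness argument goes back to
Bianchi and Egnell~\cite{BE}.

Since $q \sim 2/r^2$, the potential in $Q$ is not a compact perturbation, and it
is too strong for the Hardy inequality. At infinity, however, it only does harm
to the normal component of $v$. For a measurable set $\Omega$, let
$$
K(v, \Omega) := \int_\Omega \Big( \frac{|v|^2}{(1 + r^2)^2} + \frac{\langle U, v
\rangle^2}{1 + r^2} \Big), \qquad K(v) := K(v, \R^3).
$$

\begin{prop}
\label{prop:quad}
$(i)$ There exists $\Lambda \geq 2$ such that, for any $v \in H$,
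$$
Q(v) + \Lambda K(v) \geq \Lambda^{-1} \| \nabla v \|_{L^2}^2.
$$
$(ii)$ Let $v \in H$ be such that $\langle U, v \rangle \in L^2$ and $\cB(v) :=
Q(v) + 2 \int \langle U, v \rangle^2 \leq 0$. Then $v = b \cdot \nabla U$ for
some $b \in \R^3$.
\end{prop}

The form $K$ is not compact on $H$ either. Compactness is restored on $E$ by the
nonlinear quantity $\eta_v$.

\begin{lem}
\label{lem:tight}
Let $u = U + v \in E$ and $d = d(u, U)$. For any $R > 0$,
$$
K(v, B_R) \lesssim R + d \qquad \text{and} \qquad K(v, \R^3 \setminus B_R)
\lesssim \frac{d^2}{R^2} + \frac{d^4}{R}.
$$
\end{lem}

\begin{proof}
The first bound follows from $|v|^2 \leq 2 |u|^2 + 2 \leq 4 + 2 |\eta_v|$, since
$(1 + r^2)^{-1} \in L^2$. For the second one, we use $2 \langle U, v \rangle =
\eta_v - |v|^2$ and the H\"older inequality to write
$$
K(v, \R^3 \setminus B_R) \lesssim \frac{1}{R^2} \int \Big( \frac{|v|^2}{r^2} +
\eta_v^2 \Big) + \| v \|_{L^6}^4 \Big( \int_{r > R} \frac{dx}{r^6}
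\Big)^\frac{1}{3}.
$$
The Hardy and Sobolev inequalities conclude the proof.
\end{proof}

\begin{lem}
\label{lem:weak}
Let $u_n = U + v_n \in E$, with $d(u_n, U)$ bounded. There exists $U + v \in E$
such that, along a subsequence, $v_n \rightharpoonup v$ in $H$, $\eta_{v_n}
\rightharpoonup \eta_v$ in $L^2$, $K(v_n) \to K(v)$, and $\cE(U + v) \leq
\liminf \cE(u_n)$.
\end{lem}

\begin{proof}
We may assume that $v_n \to v$ weakly in $H$ and strongly in $L^4_{\rm loc}$.
This identifies the weak limit of $\eta_{v_n}$ and, with Lemma~\ref{lem:tight},
it gives $K(v_n) \to K(v)$. The quadratic form $Q + \Lambda K$ is continuous and
non-negative on $H$, hence weakly lower semi-continuous. The last claim then
follows from~\eqref{eq:expansion}.
\end{proof}

Theorem~\ref{thm:coer} is proved by contradiction. We say that $u_n = U + v_n
\in E$ is a \textit{degenerating sequence} if
$$
d_n := d(u_n, U) = D(u_n) > 0 \qquad \text{and} \qquad \limsup_{n \to + \infty}
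\frac{\cE(u_n)}{d_n^2} \leq 0.
$$
By translation invariance, it suffices to show that there is no such sequence.
Two properties of degenerating sequences will be used. First,
Proposition~\ref{prop:quad} gives $2 \cE(u_n) + \Lambda K(v_n) \geq
\Lambda^{-1} d_n^2$, so that
\begin{equation}
\label{eq:nonvanish}
\liminf_{n \to + \infty} \frac{K(v_n)}{d_n^2} \geq \frac{1}{\Lambda^2}.
\end{equation}
Second, by expanding the inequality $d(u_n, U_a)^2 \geq d(u_n, U)^2$, we get
\begin{equation}
\label{eq:centred}
2 \int \Big( \nabla v_n : \nabla (U_a - U) + \eta_{v_n} (q - q_a) \Big) \leq
d(U_a, U)^2 \qquad \text{for any } a \in \R^3.
\end{equation}
In each regime, a suitable limit of $v_n$ is non-zero by~\eqref{eq:nonvanish}.
A rigidity result shows that it comes from a translation, and this
contradicts~\eqref{eq:centred}. Section~\ref{sec:regimes} deals with the two
extreme regimes, by means of Proposition~\ref{prop:quad} $(ii)$ and of
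Theorem~\ref{thm:AL}.

\begin{prop}
\label{prop:regimes}
There is no degenerating sequence with $d_n \to 0$, and there is none with $d_n
\to + \infty$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:coer}]
By Proposition~\ref{prop:regimes}, the function $D$ is bounded on the set $\{
\cE \leq 0 \}$, which contains $U$. After translations, Lemma~\ref{lem:weak}
applies to a minimizing sequence, so that $\cE$ attains its infimum on $E$. Let
$u$ be any minimizer. It is locally minimizing because $E + H^1 = E$. It is not
constant because $u - U \in L^6$, and its energy in $B_R$ is $O(R)$ by
Proposition~\ref{prop:renorm}. Theorem~\ref{thm:MP} gives $u = O U_b$, and $O =
I$ since $u - U \in L^6$. Therefore $\cE \geq 0$, with equality only at the
translates of $U$.

Consider now a degenerating sequence. By Proposition~\ref{prop:regimes}, we may
assume that $d_n$ has a finite positive limit. The map $U + v$ given by
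Lemma~\ref{lem:weak} satisfies $\cE(U + v) \leq 0$, so that $U + v = U_b$ for
some $b$. By~\eqref{eq:nonvanish}, we have $b \neq 0$. Taking $a = b$
in~\eqref{eq:centred} and passing to the limit yields $2 d(U_b, U)^2 \leq d(U_b,
U)^2$, which is absurd.
\end{proof}

\subsection{Concerning stability and Theorem~\ref{thm:stab}}

Theorem~\ref{thm:coer} and Proposition~\ref{prop:cauchy} give
$$
\kappa D(u(t))^2 + \frac{1}{2} \| \partial_t u(t) \|_{L^2}^2 \leq \cE(u_0) +
\frac{1}{2} \| u_1 \|_{L^2}^2 \leq \frac{1}{2} \Big( D(u_0)^2 + \| u_1
\|_{L^2}^2 \Big).
$$
Since $\kappa \leq 1/2$, this proves Theorem~\ref{thm:stab}.

\subsection{Concerning the law of motion and Theorem~\ref{thm:motion}}

Laws of motion for defects are commonly derived from the local conservation of
momentum. This is done for planar wave vortices, on finite time intervals and in
the limit of small cores, by Jerrard~\cite{Je} and Lin~\cite{Li2}. Here the
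translation modes $\partial_i U$ are not in $L^2$, and we have no decay estimate
to prevent errors from accumulating in time.

We integrate the conservation laws only once, in the backward light cone issued
from the core. The fluxes through a light cone are the \textit{static} energy
and the \textit{static} stress of the restriction of $u$ to the cone, the stress
tensor being
$$
S_{i j}(w) := \langle \partial_i w, \partial_j w \rangle - e(w) \, \delta_{i j}.
$$
This is the case $|\nabla \tau| = 1$ of the next lemma, which is a form of the
classical flux identities.

\begin{lem}
\label{lem:flux}
Let $u$ be a smooth solution to~\eqref{eq:wave}, and let $\tau$ be a Lipschitz
function on $\R^3$ which vanishes outside a ball $B$. Set $w(x) := u(\tau(x),
x)$ and $p(x) := \partial_t u(\tau(x), x)$. Then
\begin{gather}
\label{eq:fluxE}
\int_B \Big( e(w) + \frac{1}{2} (1 - |\nabla \tau|^2) |p|^2 \Big) = \int_B \Big(
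e(u_0) + \frac{1}{2} |u_1|^2 \Big), \\
\label{eq:fluxP}
\int_B \Big( S(w) \nabla \tau + (1 - |\nabla \tau|^2) \big( \langle p, \nabla w
\rangle - \tfrac{1}{2} |p|^2 \nabla \tau \big) \Big) = \int_B \langle u_1, \nabla
u_0 \rangle.
\end{gather}
\end{lem}

By~\eqref{eq:fluxE} and Theorem~\ref{thm:coer}, the restriction $w$ lies at a
distance $O(\delta)$ from a monopole, whatever the height of the cone. This
bounds the nonlinear part of the flux in~\eqref{eq:fluxP}. Its linear part turns
out to be an exact radial derivative, up to integrable errors. It reduces to a
boundary term at the base of the cone, where $w$ is equal to $u_0$.

\begin{lem}
\label{lem:stress}
Let $w \in E$ and $d = d(w, U)$. For any $1 \leq L \leq \rho$,
$$
\bigg| \int_{B_\rho \setminus B_L} S(w) \, \omega \, dx - 4 \pi \rho \, M_\rho
w(0) \bigg| \lesssim d + d^2.
$$
\end{lem}

Finally, the position is read from the spherical means, thanks to the identity
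$\rho M_\rho h(y) = 2 y/3$ for $|y| \leq \rho$. The two lemmas are proved in
Section~\ref{sec:flux}, and Theorem~\ref{thm:motion} in
Section~\ref{sec:position}.

\subsection{Concerning angular deformations and Theorem~\ref{thm:gold}}

By finite speed of propagation, the deformation may be switched off at a
distance of order $R$. The new data belong to $E \times L^2$, with $\delta^2
\lesssim \eps^2 R$. This is a large number for large times, which is why a
coercivity estimate near the orbit would not suffice. For $R$ of order $t$, the
error $\delta^2$ in~\eqref{eq:law} is nevertheless of second order in $\eps$,
while $\Phi$ is of first order. The details are in Section~\ref{sec:gold}.

\section{Quadratic forms - Proof of Proposition~\ref{prop:quad}}
\label{sec:quad}

Consider the six-dimensional subspace $X$ of $L^2(\Sp, \R^3)$ made of the maps
\begin{equation}
\label{eq:X}
\Pi \beta + \langle \gamma, \omega \rangle \omega = \frac{2 \beta + \gamma}{3} +
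\Big( \omega \otimes \omega - \frac{I}{3} \Big) (\gamma - \beta), \qquad \beta,
\gamma \in \R^3.
\end{equation}
It contains the constants, and the last term in~\eqref{eq:X} is a spherical
harmonic of degree two. Hence $X$ is invariant under the Laplace-Beltrami
operator. It is also invariant under multiplication by $\omega \otimes \omega$.
Let $P_X$ be the orthogonal projection onto $X$, acting on each sphere $\partial
B_r$. It commutes with these two symmetric operators, with $\partial_r$, and
with radial multipliers. The splitting $v = P_X v + (v - P_X v)$ is therefore
orthogonal for the norm of $H$ and for the forms $Q$, $K$ and $\cB$. We treat
the two parts separately. In Steps 1 and 2, we may assume by density that $v \in
\cC_c^\infty(\R^3 \setminus \{ 0 \})$.

\medskip
\noindent \textbf{Step 1.} \textit{If $P_X v = 0$, then $\| \nabla v \|_{L^2}^2
\lesssim Q(v)$.}

The map $v$ has zero mean on each sphere. The Poincar\'e inequality on $\Sp$ and
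equation~\eqref{eq:f} for $f$ give
$$
Q(v) \geq \int \Big( |\partial_r v|^2 + \Big( \frac{2}{r^2} - q \Big) |v|^2
\Big) = \int f^2 |\partial_r \phi|^2, \qquad \phi := \frac{v}{f}.
$$
Since $f^2 \leq (r f^2)'$, we have on each ray
$$
\int_0^{+ \infty} f^2 |\phi|^2 \, dr \leq - 2 \int_0^{+ \infty} r f^2 \langle
\phi, \partial_r \phi \rangle \, dr.
$$
The Cauchy-Schwarz inequality then yields $\int |v|^2/r^2 \leq 4 Q(v)$. The
claim follows from the bound $q \lesssim r^{-2}$.

\medskip
\noindent \textbf{Step 2.} \textit{If $P_X v = v$, then $\| \nabla v \|_{L^2}^2
\lesssim Q(v) + C K(v)$ for some universal $C$.}

Now $v$ is given by~\eqref{eq:X}, where $\beta$ and $\gamma$ are functions of
$r$. We compute
$$
\frac{3}{4 \pi} \int_{\Sp} |v|^2 = 2 |\beta|^2 + |\gamma|^2, \quad \frac{3}{4
\pi} \int_{\Sp} \langle v, \omega \rangle^2 = |\gamma|^2, \quad \frac{3}{4 \pi}
\int_{\Sp} |\nabla_{\Sp} v|^2 = 4 |\beta - \gamma|^2,
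$$
so that
\begin{gather*}
\frac{3}{4 \pi} Q(v) = \int_0^{+ \infty} \Big( r^2 \big( 2 |\beta'|^2 +
|\gamma'|^2 \big) + W \Big) \, dr, \\
W := 4 |\beta - \gamma|^2 - r^2 q \big( 2 |\beta|^2 + |\gamma|^2 \big).
\end{gather*}
Choose $R_0 \geq 1$ such that $r^2 q \leq 2 + 1/16$ for $r \geq R_0$. Since $8
|\beta| |\gamma| \leq |\beta|^2/8 + 128 |\gamma|^2$, we have $W \geq -
|\beta|^2/4 - 127 |\gamma|^2$ for $r \geq R_0$. For $r \leq R_0$, we use $W \geq
- r^2 (2 |\beta|^2 + |\gamma|^2)$. The Hardy inequality $\int_0^{+ \infty}
|\beta|^2 \, dr \leq 4 \int_0^{+ \infty} r^2 |\beta'|^2 \, dr$ now gives
$$
\frac{3}{4 \pi} Q(v) + C K(v) \geq \int_0^{+ \infty} r^2 \big( |\beta'|^2 +
|\gamma'|^2 \big) \, dr.
$$
The right-hand side controls $\| \nabla v \|_{L^2}^2$, by the Hardy inequality
again. Statement $(i)$ follows from Steps 1 and 2.

\medskip
\noindent \textbf{Step 3.} \textit{Proof of $(ii)$.}

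We factor out the translation mode, as in~\cite{AU}. By~\eqref{eq:f}, the
positive functions $\beta_0 := f/r$ and $\gamma_0 := f'$ satisfy, for $r > 0$,
\begin{equation}
\label{eq:zeromode}
- \Delta \beta_0 + \frac{2}{r^2} (\beta_0 - \gamma_0) = q \beta_0, \qquad -
\Delta \gamma_0 + \frac{4}{r^2} (\gamma_0 - \beta_0) = (q - 2 f^2) \gamma_0.
\end{equation}
Let $\beta$ and $\gamma$ be the profiles of $P_X v$. We claim that
$$
\frac{3}{4 \pi} \cB(P_X v) \geq \int_0^{+ \infty} \bigg( 2 r^2 \beta_0^2 \Big|
\Big( \frac{\beta}{\beta_0} \Big)' \Big|^2 + r^2 \gamma_0^2 \Big| \Big(
\frac{\gamma}{\gamma_0} \Big)' \Big|^2 + 4 \beta_0 \gamma_0 \Big|
\frac{\beta}{\beta_0} - \frac{\gamma}{\gamma_0} \Big|^2 \bigg) dr.
$$
For profiles in $\cC_c^\infty(0, + \infty)$, equality holds
by~\eqref{eq:zeromode} and an integration by parts. In general, $\beta$ is a
radial map in $H$, and $\gamma$ is a radial map in $H^1(\R^3)$ because $\langle
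U, v \rangle \in L^2$. Profiles in $\cC_c^\infty(0, + \infty)$ are dense in both
spaces, and $\cB$ is continuous for these norms. The claim follows from the
Fatou lemma.

If $\cB(v) \leq 0$, the claim and Step 1 force $v = P_X v$ and $\beta/\beta_0 =
\gamma/\gamma_0 = b$ for a constant vector $b$. Thus $v = (f/r) \Pi b + f'
\langle b, \omega \rangle \omega = b \cdot \nabla U$. \qed

\section{Small and large distances - Proof of Proposition~\ref{prop:regimes}}
\label{sec:regimes}

\subsection{Small distances}

Consider a degenerating sequence with $d_n \to 0$, and set $z_n := v_n/d_n$. We
may assume that $z_n \to z$ weakly in $H$ and strongly in $L^4_{\rm loc}$. The
functions
$$
\frac{\eta_{v_n}}{d_n} = 2 \langle U, z_n \rangle + d_n |z_n|^2
$$
are bounded in $L^2$, so they converge weakly to $2 \langle U, z \rangle \in
L^2$. Lemma~\ref{lem:tight} gives $K(z_n, \R^3 \setminus B_R) \lesssim R^{-2} +
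d_n^2 R^{-1}$. Hence $K(z_n) \to K(z)$, and $z \neq 0$ by~\eqref{eq:nonvanish}.
The weak lower semi-continuity of $Q + \Lambda K$ yields
$$
\cB(z) \leq \liminf_{n \to + \infty} \Big( Q(z_n) + \frac{1}{2} \int
\frac{\eta_{v_n}^2}{d_n^2} \Big) = \liminf_{n \to + \infty} \frac{2
\cE(u_n)}{d_n^2} \leq 0.
$$
By Proposition~\ref{prop:quad}, we have $z = b \cdot \nabla U$ for some $b$.
Take $a = - d_n b$ in~\eqref{eq:centred}. Then $(U_a - U)/d_n \to z$ in $H$ and
$(q - q_a)/d_n \to 2 \langle U, z \rangle$ in $L^2$. Dividing by $d_n^2$, we
obtain in the limit $2 N \leq N$, where $N := \int (|\nabla z|^2 + 4 \langle U,
z \rangle^2) > 0$. This is a contradiction.

\subsection{Large distances}

In this regime, the limit problem concerns $\Sp$-valued maps. Set
$$
Q_\infty(z) := \int \Big( |\nabla z|^2 - \frac{2 |z|^2}{r^2} \Big), \qquad
K_\infty(z) := \int \frac{\langle h, z \rangle^2}{r^2}.
$$
The next lemma rests on the null Lagrangian argument of Lin~\cite{Li1}.

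\begin{lem}
\label{lem:harmonic}
Let $z \in H$ satisfy $|h + z| = 1$ almost everywhere and $Q_\infty(z) \leq 0$.
Then $h + z = h_b$ for some $b \in \R^3$.
\end{lem}

\begin{proof}
For a real $3 \times 3$ matrix $T$, let $G(T) := |T|^2 - (\tr T)^2 + \tr(T^2)$.
If $T$ is singular, with eigenvalues $0$, $\mu_1$ and $\mu_2$, the Schur
inequality gives
$$
(\tr T)^2 - \tr(T^2) = 2 \mu_1 \mu_2 \leq |\mu_1|^2 + |\mu_2|^2 \leq |T|^2.
$$
Hence $G(\nabla u) \geq 0$ for any $\Sp$-valued map $u$. Take $u = h + z$. Since
$\nabla h = \Pi/r$ and $2 \langle \omega, z \rangle = - |z|^2$, we have
$G(\nabla h) = 0$ and
$$
G(\nabla u) = G(\nabla z) - \frac{4}{r} \langle \omega, \partial_r z \rangle =
G(\nabla z) + \frac{2}{r} \partial_r |z|^2.
$$
The identities $\int G(\nabla z) = \int |\nabla z|^2$ and $\int r^{-1}
\partial_r |z|^2 = - \int |z|^2/r^2$ hold for test functions by integration by
parts, and on $H$ by density. Therefore $\int G(\nabla u) = Q_\infty(z) \leq 0$,
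and $G(\nabla u) = 0$ almost everywhere.

If $\tilde{u}$ is $\Sp$-valued and $\tilde{u} - u \in H^1_0(\Omega)$ for a
bounded open set $\Omega$, the same integration by parts gives
$$
\int_\Omega \big( |\nabla \tilde{u}|^2 - |\nabla u|^2 \big) = \int_\Omega \big(
G(\nabla \tilde{u}) - G(\nabla u) \big) \geq 0.
$$
Since $u - h \in L^6$, the map $u$ is not constant. By Theorem~\ref{thm:AL}, it
is equal to $O h_b$, and the same integrability forces $O = I$.
\end{proof}

Consider now a degenerating sequence with $d_n \to + \infty$. We rescale by the
length $\lambda_n := d_n^2$, and we set $z_n(x) := v_n(\lambda_n x)$ and $U^n(x)
:= U(\lambda_n x)$. Then $\| \nabla z_n \|_{L^2} \leq 1$, and $U^n - h \to 0$ in
$H$ because $U - h \in H$. We may assume that $z_n \to z$ weakly in $H$ and
strongly in $L^4_{\rm loc}$. Since
$$
\big\| 1 - |U^n + z_n|^2 \big\|_{L^2} \leq \lambda_n^{- \frac{3}{2}} \big( d_n +
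\| q \|_{L^2} \big) \to 0,
$$
we have $|h + z| = 1$ almost everywhere. Moreover, $Q(v_n) = \lambda_n Q_n(z_n)$
and $K(v_n) = \lambda_n K_n(z_n)$, where
\begin{gather*}
Q_n(\zeta) := \int \big( |\nabla \zeta|^2 - \lambda_n^2 q(\lambda_n x) |\zeta|^2
\big), \\
K_n(\zeta) := \int \bigg( \frac{\lambda_n^{-2} |\zeta|^2}{(\lambda_n^{-2} +
r^2)^2} + \frac{\langle U^n, \zeta \rangle^2}{\lambda_n^{-2} + r^2} \bigg).
\end{gather*}
The potentials in these forms are bounded by $C/r^2$. They converge to those of
$Q_\infty$ and $K_\infty$, locally uniformly away from the origin.

Let $0 < \sigma < 1$. By Lemma~\ref{lem:tight}, applied with $R = \sigma
\lambda_n$ and $R = \lambda_n/\sigma$, the regions $r < \sigma$ and $r >
1/\sigma$ contribute at most $C \sigma + o(1)$ to $K_n(z_n)$. In between, we can
pass to the limit. Hence $K_n(z_n) \to K_\infty(z)$, and $z \neq 0$
by~\eqref{eq:nonvanish}.

The form $F_n := Q_n + \Lambda K_n$ is non-negative. Denoting its polar form in
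the same way, we have $F_n(z_n) \geq 2 F_n(z_n, z) - F_n(z)$. Since $z_n/r
\rightharpoonup z/r$ in $L^2$, the dominated convergence theorem shows that the
right-hand side tends to $Q_\infty(z) + \Lambda K_\infty(z)$. Consequently,
$$
Q_\infty(z) \leq \liminf_{n \to + \infty} Q_n(z_n) \leq \liminf_{n \to + \infty}
\frac{2 \cE(u_n)}{d_n^2} \leq 0.
$$
Lemma~\ref{lem:harmonic} gives $z = h_b - h$ for some $b$. We take $a =
\lambda_n b$ in~\eqref{eq:centred} and divide by $\lambda_n$. The terms
involving $q - q_a$ tend to zero, since $\| q - q_a \|_{L^2} \lesssim 1$ and $\|
\eta_{v_n} \|_{L^2} \leq \lambda_n^{1/2}$. Besides, $U^n(\cdot - b) - U^n \to z$
in $H$. We obtain $2 \| \nabla z \|_{L^2}^2 \leq \| \nabla z \|_{L^2}^2$. This
contradiction ends the proof of Proposition~\ref{prop:regimes}. \qed

\section{Fluxes through light cones - Proofs of Lemmas~\ref{lem:flux}
and~\ref{lem:stress}}
\label{sec:flux}

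\begin{proof}[Proof of Lemma~\ref{lem:flux}]
A smooth solution satisfies
\begin{gather*}
\partial_t \Big( \frac{1}{2} |\partial_t u|^2 + e(u) \Big) = \dv \langle
\partial_t u, \nabla u \rangle, \\
\partial_t \langle \partial_t u, \partial_i u \rangle = \sum_j \partial_j \Big(
S_{i j}(u) + \frac{1}{2} |\partial_t u|^2 \delta_{i j} \Big).
\end{gather*}
If $\partial_t m = \dv J$, the divergence of the Lipschitz field $x \mapsto
\int_0^{\tau(x)} J(s, x) \, ds$ is equal to $(m + J \cdot \nabla \tau)(\tau(x),
x) - m(0, x)$. This field vanishes outside $B$, so the integral of this
expression on $B$ is zero.

It remains to compute $m + J \cdot \nabla \tau$ on the graph of $\tau$. There we
have $\partial_i u = \partial_i w - p \, \partial_i \tau$. With $\ell := \langle
p, \nabla w \rangle \cdot \nabla \tau$, this gives
\begin{gather*}
\langle \partial_t u, \nabla u \rangle = \langle p, \nabla w \rangle - |p|^2
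\nabla \tau, \qquad e(u) = e(w) - \ell + \frac{1}{2} |p|^2 |\nabla \tau|^2, \\
S(u) \nabla \tau = S(w) \nabla \tau - |\nabla \tau|^2 \Big( \langle p, \nabla w
\rangle - \frac{1}{2} |p|^2 \nabla \tau \Big).
\end{gather*}
Identities~\eqref{eq:fluxE} and~\eqref{eq:fluxP} follow by substitution.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stress}]
Write $w = U + v$, $Y := \langle v, \nabla U \rangle$ and $\Omega := B_\rho
\setminus B_L$. By~\eqref{eq:pointwise} and the identity $\langle \partial_i v,
\partial_j U \rangle = \partial_i Y_j - \langle v, \partial_i \partial_j U
\rangle$, we can split $S(w) = S^0 + S^1 + S^2$, with
\begin{align*}
S^0_{i j} & := S_{i j}(U) + \partial_i Y_j - \delta_{i j} \dv Y, \\
S^1_{i j} & := \langle \partial_i U, \partial_j v \rangle - \langle \partial_j
\partial_i U, v \rangle, \\
S^2_{i j} & := \langle \partial_i v, \partial_j v \rangle - \delta_{i j} \Big(
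\frac{1}{2} |\nabla v|^2 - \frac{1}{2} q |v|^2 + \frac{1}{4} \eta_v^2 \Big).
\end{align*}
The tensor $S^0$ is locally integrable, and $\sum_j \partial_j S^0_{i j} = 0$ in
the sense of distributions. The field equal to $\omega$ on $\Omega$ and to zero
elsewhere is the gradient of a compactly supported Lipschitz function. Hence
$\int_\Omega S^0 \omega = 0$. The Hardy inequality gives $\| S^2 \|_{L^1}
\lesssim d^2$.

We are left with $(S^1 \omega)_i = \langle \partial_i U, \partial_r v \rangle -
\langle \partial_r \partial_i U, v \rangle$. We write $\partial_i U = \Pi e_i/r
+ Z$, where $|Z| \lesssim r^{-3}$ by Lemma~\ref{lem:profile}. After an
integration by parts in $r$, the contribution of $Z$ is
$$
2 \int_\Omega \Big\langle Z, \partial_r v + \frac{v}{r} \Big\rangle - \bigg[ r^2
\int_{\Sp} \langle Z, v \rangle \, d\omega \bigg]_{r = L}^{r = \rho}.
$$
It is $O(d)$ by the Hardy inequality and~\eqref{eq:trace}. The contribution of
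$\Pi e_i/r$ is the $i$-th component of
$$
\int_L^\rho \int_{\Sp} \Pi \big( r \partial_r v + v \big) \, d\omega \, dr =
\bigg[ r \int_{\Sp} \Pi v \, d\omega \bigg]_{r = L}^{r = \rho}.
$$
This leaves a boundary term at $r = L$, which is $O(d \sqrt{L})$
by~\eqref{eq:trace}. We have thus proved that
\begin{equation}
\label{eq:twoends}
\int_\Omega S(w) \, \omega = \bigg[ r \int_{\Sp} \Pi v \, d\omega \bigg]_{r =
L}^{r = \rho} + O(d + d^2).
\end{equation}

We next remove the projection $\Pi$. Let $n(r) := r \int_{\Sp} \langle v, \omega
\rangle \omega \, d\omega$. The Hardy inequality gives $\| n' \|_{L^2(0, +
\infty)} \lesssim d$. Since $2 f \langle v, \omega \rangle = \eta_v - |v|^2$, we
infer from~\eqref{eq:trace} that, for almost every $r \geq 1$,
$$
|n(r)| \lesssim r \int_{\Sp} |\eta_v| \, d\omega + d^2.
$$
The mean of $|n|$ on any unit interval in $[1, + \infty)$ is therefore $O(d +
d^2)$, and so is $|n(r)|$ for every $r \geq 1$. As $M_r U(0) = 0$,
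identity~\eqref{eq:twoends} becomes
\begin{equation}
\label{eq:stress}
\int_{B_\rho \setminus B_L} S(w) \, \omega = 4 \pi \rho \, M_\rho w(0) - 4 \pi L
\, M_L w(0) + O(d + d^2),
\end{equation}
with a universal constant in the error. By~\eqref{eq:trace}, the term at $r = L$
is $O(d \sqrt{L})$. This gives the estimate of Lemma~\ref{lem:stress} uniformly
in $\rho$. As an exception to our convention, the constant in that statement
depends on $L$, and its precise form is
\begin{equation}
\label{eq:stressL}
\bigg| \int_{B_\rho \setminus B_L} S(w) \, \omega - 4 \pi \rho \, M_\rho w(0)
\bigg| \leq C \big( d \sqrt{L} + d^2 \big),
\end{equation}
with $C$ universal. Only~\eqref{eq:stressL} is used below.
\end{proof}

\section{Position of the core - Proofs of Theorem~\ref{thm:motion} and
Corollary~\ref{cor:drift}}
\label{sec:position}

We begin with a H\"older estimate for the function $\Phi$ in~\eqref{eq:Phi}.

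\begin{lem}
\label{lem:holder}
Let $t, t' \geq 0$ and $y, y' \in \R^3$, with $|y| \leq t/2$. Set $s := |t - t'|
+ |y - y'|$. Then $|\Phi(t, y) - \Phi(t', y')| \lesssim \delta \sqrt{s}$.
\end{lem}

\begin{proof}
The operator $t M_t$ is the Fourier multiplier $\sin(t |k|)/|k|$. The increment
of the first term in $\Phi$ is thus bounded by a multiple of
$$
\int \min \{ 1, s |k| \} \frac{|\widehat{v_0}(k)|}{|k|} \, dk \lesssim \| \nabla
v_0 \|_{L^2} \bigg( \int \frac{\min \{ 1, s^2 |k|^2 \}}{|k|^4} \, dk
\bigg)^\frac{1}{2} \lesssim \delta \sqrt{s}.
$$
The symmetric difference of $B_t(y)$ and $B_{t'}(y')$ lies in the shell $\Sigma
:= \{ x : | \, |x - y| - t| \leq s \}$. If $s \leq t/4$, then $|x| \geq t/4$ on
$\Sigma$, and $|\Sigma| \lesssim t^2 s$. Otherwise $|x| \leq 7 s$ on $\Sigma$.
In both cases $\int_\Sigma |x|^{-2} \lesssim s$, and the Cauchy-Schwarz
inequality takes care of the second term.
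\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:motion}]
We may assume that $\delta > 0$. Set $C_1 := (2/\kappa)^{1/2} \geq 2$ and $\mu :=
\delta (1 + \delta)$. In Steps 1 to 3, we assume that the data are smooth, and
we prove~\eqref{eq:law} for any point $a$ such that
\begin{equation}
\label{eq:almost}
d(u(t), U_a) \leq C_1 \delta.
\end{equation}
With the constant $L_0$ of Lemma~\ref{lem:means}, let
$$
L := L_0 + (48 C_1 \delta)^2, \qquad \rho := t + L, \qquad \tau(x) := \min \big\{
t, (\rho - |x - a|)_+ \big\}.
$$
Observe that $\delta \sqrt{L} \lesssim \mu$. The graph of $\tau$ is a truncated
light cone. The map $w(x) := u(\tau(x), x)$ is equal to $u(t)$ on $B_L(a)$ and
to $u_0$ outside $B_\rho(a)$. It belongs to $u_0 + H^1 \subset E$,
and~\eqref{eq:fluxE} gives
$$
\cE(w) \leq \cE(u_0) + \frac{1}{2} \| u_1 \|_{L^2}^2 \leq \frac{\delta^2}{2}.
$$
By Theorem~\ref{thm:coer}, there exists $b \in \R^3$ such that $d(w, U_b) \leq
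C_1 \delta$.

\medskip
\noindent \textbf{Step 1.} \textit{The top of the cone.}

On $\partial B_L(a)$, we have $U_b = U_a + (u(t) - U_a) - (w - U_b)$, and $U_a$
has zero mean. Hence, by~\eqref{eq:trace},
$$
|M_L U(a - b)| \leq \frac{2 C_1 \delta}{\sqrt{L}} \leq \frac{1}{6}.
$$
Lemma~\ref{lem:means} gives $|a - b| \leq L/2$ and $|a - b| \leq 6 C_1 \delta
\sqrt{L} \lesssim \mu$. By Lemma~\ref{lem:translates}, we get $d(U_a, U_b)
\lesssim \delta$, and therefore
\begin{equation}
\label{eq:wclose}
d(w, U_a) \lesssim \delta.
\end{equation}

\noindent \textbf{Step 2.} \textit{The base of the cone.}

On $\partial B_\rho(a)$, we have $U = U_b + (w - U_b) - v_0$. Since $|a - b| \leq
\rho/2$, Lemma~\ref{lem:means} and~\eqref{eq:trace} yield
$$
|M_\rho U(a)| \leq \frac{|a - b|}{\rho} + \frac{(C_1 + 1) \delta}{\sqrt{\rho}}
\leq \frac{8 C_1 \delta}{\sqrt{\rho}} \leq \frac{1}{6}.
$$
By Lemma~\ref{lem:means} again,
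\begin{equation}
\label{eq:base}
|a| \leq \frac{\rho}{2}, \qquad |a| \leq 24 C_1 \delta \sqrt{\rho}, \qquad \Big|
\rho M_\rho U(a) - \frac{2 a}{3} \Big| \leq \frac{|a|}{3 \rho} \lesssim \delta.
\end{equation}
The second of these bounds is the first inequality in~\eqref{eq:law}.

\medskip
\noindent \textbf{Step 3.} \textit{The balance of momentum.}

Let $\nu := (x - a)/|x - a|$. We have $\nabla \tau = 0$ on $B_L(a)$ and $\nabla
\tau = - \nu$ on $B_\rho(a) \setminus B_L(a)$. Identity~\eqref{eq:fluxP} reads
$$
\int_{B_\rho(a) \setminus B_L(a)} S(w) \nu = \int_{B_L(a)} \langle \partial_t
u(t), \nabla u(t) \rangle - \int_{B_\rho(a)} \langle u_1, \nabla u_0 \rangle.
$$
We apply~\eqref{eq:stressL} to $w(\cdot + a)$. By~\eqref{eq:wclose}, the error is
$O(\delta \sqrt{L} + \delta^2) = O(\mu)$. In view of~\eqref{eq:base}, the
left-hand side is thus equal to
$$
4 \pi \rho M_\rho u_0(a) + O(\mu) = \frac{8 \pi}{3} a + 4 \pi \rho M_\rho v_0(a)
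+ O(\mu).
$$
By Theorem~\ref{thm:stab} and~\eqref{eq:almost}, the first term on the right is
bounded by
$$
\| \partial_t u(t) \|_{L^2} \big( C_1 \delta + \| \nabla U \|_{L^2(B_L)} \big)
\lesssim \delta \big( \delta + \sqrt{L} \big) \lesssim \mu.
$$
In the last term, we may replace $\nabla u_0$ by $\nabla h$ with an error
$O(\mu)$, because $\| \nabla (u_0 - h) \|_{L^2} \lesssim 1 + \delta$. Since
$\langle u_1, \nabla h \rangle = \Pi u_1/r$, we arrive at $a = \Phi(\rho, a) +
O(\mu)$, with universal constants. Finally, Lemma~\ref{lem:holder} applies since
$|a| \leq \rho/2$, and it gives $|\Phi(\rho, a) - \Phi(t, a)| \lesssim \delta
\sqrt{L} \lesssim \mu$. This proves the second inequality in~\eqref{eq:law}.

\medskip
\noindent \textbf{Step 4.} \textit{General data, and proof
of~\eqref{eq:explicit}.}

We mollify $v_0$ and $u_1$ to get smooth data such that $u_0^n - u_0 \to 0$ in
$H^1$ and $u_1^n \to u_1$ in $L^2$. By Appendices~\ref{sec:spaces}
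and~\ref{sec:cauchy}, we have $\delta_n \to \delta$ and $d(u^n(t), u(t)) \to 0$,
and the functions $\Phi^n$ converge pointwise to $\Phi$. A centre $a = a(t)$ of
$u(t)$ satisfies $d(u(t), U_a) \leq C_1 \delta/2$ by Theorem~\ref{thm:stab}. It
therefore satisfies~\eqref{eq:almost} for $u^n$ and $\delta_n$ when $n$ is
large. We obtain~\eqref{eq:law} in the limit.

By~\eqref{eq:law} and Lemma~\ref{lem:holder} with $y = 0$,
$$
|a - A(t)| \lesssim \mu + \delta |a|^\frac{1}{2} \leq \mu + \delta
|A(t)|^\frac{1}{2} + \delta |a - A(t)|^\frac{1}{2}.
$$
The Young inequality absorbs the last term, and~\eqref{eq:explicit} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drift}]
We have $A(0) = 0$ and
$$
A'(t) = - \frac{3}{8 \pi} \int_{\Sp} \big( v_0 + t \, \partial_r v_0 + t \, \Pi
u_1 \big)(t \omega) \, d\omega.
$$
By the Hardy inequality, $A' \in L^2(0, + \infty)$. Hence $A(t) = o(\sqrt{t})$,
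and $(i)$ follows from~\eqref{eq:explicit}.

For $(ii)$, take $u_1(x) := - \Pi \, \Gamma'(r)/r$. Since $\int_{\Sp} \Pi \,
d\omega = \frac{8 \pi}{3} I$, we have $\delta^2 = \frac{8 \pi}{3} \| \Gamma'
\|_{L^2}^2$ and $A = \Gamma$, so the estimate is~\eqref{eq:explicit}. In
particular, let $\Gamma(t) = \eps ((1 + t)^\alpha - 1) e_3$, with $\eps > 0$ and
$0 < \alpha < 1/2$. Then $\delta$ is proportional to $\eps$, and $a(t) \sim \eps
t^\alpha e_3$. Theorem~\ref{thm:stab} and Lemma~\ref{lem:translates} show that
$d(u(t), U) \to + \infty$.

For $(iii)$, recall Newton's theorem: the mean of $1/|x|$ on any sphere of radius
$t$ is at most $1/t$. It gives $|\Phi| \lesssim \eps$, so that $|a(t)| \lesssim
\eps$ by~\eqref{eq:law}. Theorem~\ref{thm:stab} and Lemma~\ref{lem:translates}
give the conclusion for $t \geq 0$, and time reversal gives it for $t \leq 0$.
\end{proof}

\section{Deformations at infinity - Proof of Theorem~\ref{thm:gold}}
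\label{sec:gold}

Fix $t \geq 0$ and $R \geq 1 + t$, and set $\sigma := \eps \sqrt{R}$. Let $0
\leq \chi \leq 1$ be a fixed smooth function, equal to $1$ on $[0, 2]$ and to
$0$ on $[3, + \infty)$. Define
$$
\tilde{u}_0(x) := f(r) \, \frac{\omega + \chi(r/R) (g(\omega) - \omega)}{|\omega
+ \chi(r/R) (g(\omega) - \omega)|}, \qquad \tilde{v}_0 := \tilde{u}_0 - U.
$$
The denominator is at least $1/2$. We have $|\tilde{u}_0| = |U|$, the map
$\tilde{v}_0$ vanishes outside $B_{3 R}$, and $|\nabla \tilde{v}_0| \lesssim
\eps/r$. Hence $\tilde{u}_0 \in E$ and $d(\tilde{u}_0, U) \lesssim \sigma$. Let
$\tilde{u}$ be the solution with data $(\tilde{u}_0, 0)$. Since $\tilde{u}_0 =
u_0$ on $B_{2 R}$, the pairs $(\tilde{u}, \partial_t \tilde{u})$ and $(u,
\partial_t u)$ agree on $B_R$ at time $t$.

Let $a$ be a centre of $\tilde{u}(t)$, and let $\Phi$ be associated to the data
$(\tilde{u}_0, 0)$. Theorem~\ref{thm:motion} gives
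$$
|a| \lesssim \eps R \qquad \text{and} \qquad |a - \Phi(t, a)| \lesssim \sigma +
\sigma^2.
$$
By the bound on $\nabla \tilde{v}_0$ and Newton's theorem, the function $\Phi(t,
\cdot)$ is Lipschitz with a constant $O(\eps)$. Thus $|\Phi(t, a) - \Phi(t, 0)|
\lesssim \eps^2 R = \sigma^2$. On the other hand, $\Phi(t, 0) = f(t) \, c t$,
and $(1 - f(t)) |c| t \lesssim \eps \leq \sigma$. Altogether,
$$
|a - c t| \lesssim \sigma + \sigma^2.
$$
Lemma~\ref{lem:translates} yields $d(U_a, U_{c t}) \lesssim \sigma$. With
Theorem~\ref{thm:stab}, we conclude that
$$
d(\tilde{u}(t), U_{c t})^2 + \| \partial_t \tilde{u}(t) \|_{L^2}^2 \lesssim
\eps^2 R.
$$
It remains to restrict the integrals to $B_R$. \qed

\appendix
\numberwithin{lem}{section}

\section{Properties of the monopole}

The profile $f$ is the unique solution to
\begin{equation}
\label{eq:f}
f'' + \frac{2}{r} f' - \frac{2}{r^2} f + (1 - f^2) f = 0, \qquad f(0) = 0,
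\qquad f(+ \infty) = 1.
\end{equation}

\begin{lem}
\label{lem:profile}
The map $U$ is smooth. We have $0 < f < 1$ on $(0, + \infty)$, $f' > 0$ on $[0,
+ \infty)$, and $r^2 q \to 2$ as $r \to + \infty$. Moreover,
$$
(1 + r) |\nabla U| + (1 + r)^2 \big( q + |\nabla^2 U| \big) + (1 + r)^3 f'
\lesssim 1.
$$
In particular, $|U - h| + r |\nabla (U - h)| \lesssim (1 + r)^{-2}$, the maps $U
- h$ and $\partial_i U$ belong to $H$, and $q \in H^1(\R^3)$.
\end{lem}

\begin{proof}
These properties are in~\cite[Section 2]{MP}, where it is shown that $f$ is
increasing and that $f'(0) > 0$. If $\gamma_0 = f'$ vanished at some $r > 0$, it
would have a minimum there, which the second equation in~\eqref{eq:zeromode}
forbids. The last assertions follow from $U - h = (f - 1) h$.
\end{proof}

\begin{lem}
\label{lem:translates}
The translates of $U$ belong to $E$, and $d(U_a, U_b)^2$ is comparable to $\min
\{ |a - b|^2, |a - b| \}$. In particular, every map in $E$ has a centre, and $|a
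- b| \lesssim \sigma + \sigma^2$ implies $d(U_a, U_b) \lesssim \sigma$.
\end{lem}

\begin{proof}
We may take $b = 0$. Since $\partial_i U \in H$ and $\partial_i q \in L^2$, the
map $a \mapsto (U_a - U, q_a - q)$ is of class $\cC^1$ with values in $H \times
L^2$. Its differential at the origin is injective, because $\nabla U(0) = f'(0)
I$. It vanishes only at $a = 0$, because $U$ has a single zero. This proves the
comparison for bounded $a$. For large $a$, we use $\| q_a - q \|_{L^2} \lesssim
1$ and
$$
\| \nabla (U_a - U) \|_{L^2} = \| \nabla (h_a - h) \|_{L^2} + O(1) =
|a|^\frac{1}{2} \| \nabla (h_{e_3} - h) \|_{L^2} + O(1). \qedhere
$$
\end{proof}

\begin{lem}
\label{lem:means}
There exists $L_0 \geq 1$ such that the following holds for $\rho \geq L_0$ and
$y \in \R^3$. If $|M_\rho U(y)| \leq 1/6$, then $|y| \leq \rho/2$. If $|y| \leq
\rho/2$, then
$$
\Big| \rho M_\rho U(y) - \frac{2 y}{3} \Big| \leq \frac{|y|}{3 \rho}, \qquad
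\text{and hence} \qquad \frac{|y|}{3} \leq \rho \, |M_\rho U(y)| \leq |y|.
$$
\end{lem}

\begin{proof}
The mean of $|x|$ on $\partial B_\rho(y)$ is $\rho + |y|^2/(3 \rho)$ for $|y|
\leq \rho$, and $|y| + \rho^2/(3 |y|)$ for $|y| \geq \rho$. Since $h = \nabla
|x|$, we get $M_\rho h(y) = 2 y/(3 \rho)$ in the first case and $|M_\rho h(y)|
\geq 2/3$ in the second one. As $|U - h| \lesssim 1/r$, Newton's theorem gives
$|M_\rho (U - h)(y)| \leq 1/6$ for large $\rho$. The first claim follows. The
map $U - h$ is odd, so that $M_\rho (U - h)(0) = 0$. For $|y| \leq \rho/2$, the
mean value inequality and Lemma~\ref{lem:profile} give $|M_\rho (U - h)(y)|
\lesssim |y| \rho^{-3}$. The second claim follows for large $\rho$.
\end{proof}

\section{Properties of the spaces \textit{H} and \textit{E}}
\label{sec:spaces}

The space $\cC_c^\infty(\R^3 \setminus \{ 0 \})$ is dense in $H$, and the Sobolev
and Hardy inequalities read $\| v \|_{L^6} + \| v/r \|_{L^2} \lesssim \| \nabla
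v \|_{L^2}$. On each ray issued from a point $y$, the Cauchy-Schwarz inequality
gives
$$
|v(y + \rho \omega)|^2 \leq \frac{1}{\rho} \int_\rho^{+ \infty} |\nabla v(y + s
\omega)|^2 s^2 \, ds.
$$
After integration in $\omega$, we obtain the trace inequality
\begin{equation}
\label{eq:trace}
\big( M_\rho |v|(y) \big)^2 \leq M_\rho \big( |v|^2 \big)(y) \leq \frac{1}{\rho}
\| \nabla v \|_{L^2}^2, \qquad v \in H, \quad y \in \R^3, \quad \rho > 0.
\end{equation}

Let $u = U + v \in E$ and $z \in H^1$. The H\"older inequality gives
$$
\big\| |u + z|^2 - |u|^2 \big\|_{L^2} \leq 2 \| z \|_{L^2} + 2 \| v \|_{L^6} \| z
\|_{L^3} + \| z \|_{L^4}^2.
$$
Therefore $E + H^1 = E$, and $d(u + z, u) \to 0$ as $z \to 0$ in $H^1$. The
invariance of $E$ by translations follows from Lemma~\ref{lem:translates}.

\section{On the Cauchy problem}
\label{sec:cauchy}

Up to a linear term, equation~\eqref{eq:wave} is the defocusing cubic wave
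equation, whose theory is classical~\cite{Jo, SS}. The nonlinearity $F(u) := (1
- |u|^2) u$ is Lipschitz from bounded subsets of $H^1$ to $L^2$. For data in
$H^1 \times L^2$, the identity
$$
\frac{d}{dt} \int \Big( \frac{|\partial_t u|^2 + |\nabla u|^2 + |u|^2}{2} +
\frac{|u|^4}{4} \Big) = 2 \int \langle u, \partial_t u \rangle
$$
prevents blow-up. Propagation has speed at most one. By localization, any data
in $H^1_{\rm loc} \times L^2_{\rm loc}$ give rise to a unique solution in
$\cC^0(\R, H^1_{\rm loc}) \cap \cC^1(\R, L^2_{\rm loc})$, which is smooth if the
data are.

\begin{proof}[Proof of Proposition~\ref{prop:cauchy}]
Let $u_0 = U + v_0 \in E$. Since $|F(u_0)| \lesssim |1 - |u_0|^2| + |v_0|^3$, we
have $F(u_0) \in L^2$. By the H\"older and Sobolev inequalities, the map $z
\mapsto F(u_0 + z)$ is Lipschitz from bounded subsets of $H^1$ to $L^2$. In
terms of $z = u - u_0$, the Cauchy problem reads
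\begin{align*}
z(t) = {} & \big( \cos(t |\nabla|) - 1 \big) v_0 + \frac{\sin(t
|\nabla|)}{|\nabla|} u_1 \\
& + \int_0^t \frac{\sin((t - s) |\nabla|)}{|\nabla|} \big( F(u_0 + z(s)) - F(U)
\big) \, ds.
\end{align*}
The first two terms belong to $\cC^0([- 1, 1], H^1) \cap \cC^1([- 1, 1], L^2)$,
with norms $O(\delta)$. The contraction principle provides a local solution in
this class. By translation invariance, its lifespan is bounded below in terms of
$D(u_0) + \| u_1 \|_{L^2}$ only.

The map $v = u - U$ solves $\partial_t^2 v - \Delta v = F(u) - F(U) = q v -
\eta_v u$, whose right-hand side is continuous in time with values in $L^2$. The
energy identity for the linear wave equation gives
$$
\frac{1}{2} \frac{d}{dt} \int \big( |\partial_t v|^2 + |\nabla v|^2 \big) = \int
\langle q v - \eta_v u, \partial_t v \rangle = \frac{d}{dt} \int \Big(
\frac{1}{2} q |v|^2 - \frac{1}{4} \eta_v^2 \Big).
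$$
The last equality holds because the functional on the right is of class $\cC^1$
on $v_0 + H^1$, with a gradient $q v - \eta_v u$ that is continuous with values
in $L^2$. By~\eqref{eq:expansion}, the total energy is conserved.
Theorem~\ref{thm:coer} then bounds $D(u(t)) + \| \partial_t u(t) \|_{L^2}$, so
that the construction extends to all times.
\end{proof}

The same Lipschitz estimates give the continuity property used in
Section~\ref{sec:position}: if $u_0^n - u_0 \to 0$ in $H^1$ and $u_1^n \to u_1$
in $L^2$, then $u^n(t) - u(t) \to 0$ in $H^1$ for any $t$.

\end{document}
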